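# Stokes flow through an elastic skeleton with moving pores: Cauchy problem, uniform stability and derivation of the nonlinear Biot equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a nonlinearly elastic body whose periodic pores, of size $\varepsilon$, are filled with a Stokes fluid. The fluid equations hold in the deformed pores, so the interface is a free boundary. For loads below a threshold independent of $\varepsilon$, we show that this problem has a global strong solution, and that the solution converges to that of Biot's finite-strain equations of poroelasticity. In the limit, stress, porosity and permeability are nonlinear functions of strain and pressure. The error is of order $\varepsilon$, uniformly in space and time. The rigorous derivations of Biot's equations known to us keep the interface fixed.

The proof is based on a stability estimate that is uniform in $\varepsilon$. As Höfer and Schubert do for sedimenting particles, we compare solutions in Lagrangian variables and use the coercivity of the viscous dissipation.

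## 1 Introduction

Biot's equations describe the slow deformation of a porous solid saturated with fluid. This paper derives their finite-strain form from a model that resolves every pore and lets the pores move.

Let $1/\varepsilon\in\mathbb N$. The torus $\mathbb T=\mathbb R^3/\mathbb Z^3$ is divided into an $\varepsilon$-periodic solid part $\Omega_s$ and a pore space $\Omega_f$, with interface $\Gamma_\varepsilon$. The solid has stored energy $W$ and is deformed by $\Phi=\mathrm{id}+d$. The fluid, with velocity $v$ and pressure $q$, fills $\mathcal F(t)=\mathbb T\setminus\Phi(t,\overline{\Omega_s})$. In dimensionless form,

$$
\begin{cases}
-\operatorname{div}W'(\nabla\Phi)=b_\varepsilon&\text{in }\Omega_s,\\
-\varepsilon^2\Delta v+\nabla q=0,\quad \operatorname{div}v=0&\text{in }\mathcal F(t),\\
v\circ\Phi=\partial_t\Phi,\quad W'(\nabla\Phi)\nu=(\sigma\circ\Phi)(\operatorname{cof}\nabla\Phi)\nu&\text{on }\Gamma_\varepsilon .
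\end{cases}\tag{1.1}
$$

Here $\sigma=2\varepsilon^2\operatorname{sym}\nabla v-qI$, and $\nu$ is the outer normal of $\Omega_s$. The load is $b_\varepsilon=b-|\Omega_s|^{-1}\int_{\Omega_s}b$, since the total force on a periodic medium must vanish. The medium is at rest for $t\le0$, and we fix translations by $\int_{\Omega_s}d=0$. The viscosity $\varepsilon^2$ makes the drag in the pores comparable to the elastic forces.

The expected limit is the nonlinear Biot system for a displacement $d_*$ and a pore pressure $p_*$:

$$
\begin{cases}
-\operatorname{div}\partial_F\mathcal G(F,p_*)=|Y_s|\,b,\qquad F=I+\nabla d_*,\\
\partial_t m(F,p_*)=\operatorname{div}\big(\mathcal K(F,p_*)\nabla p_*\big).
\end{cases}\tag{1.2}
$$

The number $|Y_s|$ is the solid volume fraction. The potential $\mathcal G$, the fluid content $m$ and the permeability $\mathcal K$ are given by cell problems, see Section 2.1. We prove that if $b$ has size $\delta\le\delta_0$, then

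$$
\|d-d_*\|_{L^\infty}+\|q\circ\Phi-p_*\|_{L^\infty}\le C\delta\varepsilon\tag{1.3}
$$

for all times (Theorem 2.4). The threshold $\delta_0$ does not depend on $\varepsilon$. For $\varepsilon\ll\delta$, the interface may therefore travel across many pore diameters, and the error in (1.3) is much smaller than the nonlinear terms, which have size $\delta^2$.

### 1.1 Previous results

**The linear theory.** Biot proposed the linear equations in [Bio41] and a finite-strain theory in [Bio72]. Burridge and Keller [BK81] obtained the linear equations by formal two-scale expansions. Rigorous derivations are given in [CFGM01, MW12]. They start from the linearized interaction problem, in which the fluid equations are solved in the undeformed pores. For a rigid skeleton one obtains Darcy's law [Tar80, All89].

**Moving pores.** Nonlinear poroelastic models with deformation-dependent cell problems have been obtained by formal expansions in [BPE14, CBHO17, MP21]. Wiedemann and Peter [WP24] rigorously homogenized the Stokes equations in pores whose motion is prescribed. For nonlinear elasticity without a fluid, quantitative homogenization under small loads is due to Neukamm and Schäffner [NS18]. Existence results for nonlinearly elastic bodies in a fluid, such as [CS06, BKS24], concern a single geometry and give no bounds as the pore size vanishes.

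To the best of our knowledge, neither (1.2) nor its linearization has been rigorously derived from a model with a moving elastic interface.

**Suspensions.** Freely moving obstacles have been treated for rigid particles of vanishing volume fraction. The Vlasov–Stokes equation is derived for very small inertia in [HS23] and for monokinetic data in [HMS25]. Very heavy particles in a Navier–Stokes fluid are studied in [BFRZ24].

### 1.2 Key novelties and elements of the proof

The result has the following limitations.

- The load is small, although independently of $\varepsilon$, and the medium starts from rest. Large loads, under which the skeleton may buckle or pores may close, remain open.
- The microstructure is periodic and there is no outer boundary.
- Inertia is neglected in both phases.

**Stability uniformly in a fast relaxation rate.** A related mechanism appears in [HS23, Section 6]. There, solutions of a particle–fluid system are compared along trajectories. The friction acts coercively on the velocity difference, and the terms caused by the displacement are treated as sources. The resulting stability constant does not depend on the relaxation rate, and the estimate extends to approximate solutions.

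In (1.1) the skeleton takes the place of the particles, and the pores relax at rate $\varepsilon^{-2}$. The elastic energy of the difference of two displacements replaces the Wasserstein distance. Lemma 3.2 shows that the dissipation controls both the strain rate of the pore walls and the slip of the fluid. It is the counterpart of [HS23, Lemmas 3.2 and 3.3], which go back to [Höf18]. We carry out the energy argument for each temporal frequency.

**Control of the geometry.** An energy bound does not keep the pores open, because passing from $L^2$ to $L^\infty$ on the pore scale costs a factor $\varepsilon^{-3/2}$. We recover this factor by taking differences along the period lattice, a familiar device in periodic homogenization [MS92]. Regularity within a cell comes from an estimate for the Lamé–Stokes transmission problem that is uniform in the frequency (Appendix A).

**The nonlinear terms.** Estimated directly, some of the terms produced by the moving interface are too large by a factor $1/\varepsilon$. Piola's identity removes this factor. The estimates then close in norms that give the skeleton up to half a time derivative more than the fluid.

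### 1.3 Structure of the remainder of the paper

Section 2 states the results and fixes notation. Section 3 collects estimates in the perforated domains. Section 4 treats the cell problems and the Biot system. Section 5 proves the uniform stability estimate and solves (1.1). Section 6 proves convergence.

## 2 Main results

We work under the following assumptions.

- **(H1)** $\mathbb T$ is the disjoint union of two nonempty open sets $Y_s,Y_f$ and their common $C^\infty$ boundary $\Gamma$. Their periodic lifts $E_s,E_f\subset\mathbb R^3$ are connected. We set $\Omega_\bullet=\{x\in\mathbb T:x/\varepsilon\in Y_\bullet\}$ for $\bullet\in\{s,f\}$.
- **(H2)** $W$ is real analytic near $I$, $W'(I)=0$, and $\mathbb C=W''(I)$ satisfies $\mathbb CH:H\ge c|\operatorname{sym}H|^2$ for some $c>0$.
- **(H3)** $b\in H^{12}(\mathbb R\times\mathbb T)$ vanishes for $t\le0$, and $\int_{\mathbb T}b\,dx=0$. We write $\delta=\|b\|_{H^{12}}$.

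For example, $\Gamma$ may be the surface $\sum_j\cos2\pi y_j=0$ and $W$ the Saint Venant–Kirchhoff energy. All constants below depend only on $Y_s$ and $W$.

### 2.1 Well-posedness of the nonlinear Biot system

Given $(F,P)\in\mathbb R^{3\times3}\times\mathbb R$, we seek a continuous $\theta:\mathbb T\to\mathbb R^3$, harmonic in $Y_f$ and of mean zero on $Y_s$. With $G_0=F+\nabla_y\theta$ and $A_0=\operatorname{cof}G_0$, it should satisfy

$$
\operatorname{div}_yW'(G_0)=0\ \text{ in }Y_s,\qquad W'(G_0)\nu=-PA_0\nu\ \text{ on }\Gamma.\tag{2.1}
$$

Given also $\xi\in\mathbb R^3$, we seek $(\zeta,\pi)$ on $Y_f$, with $\zeta=0$ on $\Gamma$ and $\int_{Y_f}\pi=0$, such that

$$
\operatorname{div}_yT_1=A_0\xi,\qquad A_0:\nabla_y\zeta=0,\qquad T_1:=\big(2\operatorname{sym}(\nabla_y\zeta\,G_0^{-1})-\pi I\big)A_0.\tag{2.2}
$$

This is Darcy's cell problem in the deformed pore, pulled back to $Y_f$. Define

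$$
\mathcal G=\int_{Y_s}W(G_0)-P\int_{Y_f}\det G_0,\qquad m=\int_{Y_f}\det G_0,\qquad \mathcal K\xi=-\int_{Y_f}A_0^T\zeta .
$$

**Lemma 2.1.** *For $(F,P)$ near $(I,0)$ the following holds.*

*(i) Problem (2.1) has a unique small solution $\theta\in H^6(Y_s)$, and (2.2) has a unique solution in $H^6(Y_f)\times H^5(Y_f)$, linear in $\xi$. Both are analytic in $(F,P)$, and $\theta(I,0)=0$.*

*(ii) Let $T_0=W'(G_0)$ in $Y_s$ and $T_0=-PA_0$ in $Y_f$. Then $\operatorname{div}_yT_0=0$ on $\mathbb T$, $\partial_F\mathcal G=\int_{\mathbb T}T_0$ and $\partial_P\mathcal G=-m$.*

*(iii) Let $\mathbb C_*=\partial_F^2\mathcal G$, $\alpha_*=\partial_Fm$, $c_*=\partial_Pm$ and $\mathcal K_*=\mathcal K$, all evaluated at $(I,0)$. Then $\mathbb C_*H:H\gtrsim|\operatorname{sym}H|^2$, $c_*>0$, and $\mathcal K_*$ is symmetric positive definite.*

The linearization of (1.2) is the classical Biot system

$$
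-\operatorname{div}(\mathbb C_*\nabla d_L-\alpha_*p_L)=|Y_s|b,\qquad \partial_t(\alpha_*:\nabla d_L+c_*p_L)=\operatorname{div}(\mathcal K_*\nabla p_L).\tag{2.3}
$$

Let $\mathcal Z$ be the space of pairs $(d_*,p_*)$ that vanish for $t\le0$, satisfy $\int_{\mathbb T}d_*\,dx=0$, and have finite norm

$$
\|(d_*,p_*)\|_{\mathcal Z}=\|\langle\partial_t\rangle^{1/2}(\nabla d_*,p_*)\|_{H^{11}(\mathbb R\times\mathbb T)}+\|\nabla p_*\|_{H^{11}(\mathbb R\times\mathbb T)} .
$$

**Theorem 2.2.** *There are $\delta_0,r_0,C>0$ such that for $\delta\le\delta_0$ the system (1.2) has exactly one solution in the ball of radius $r_0$ in $\mathcal Z$. It satisfies $\|(d_*,p_*)\|_{\mathcal Z}\le C\delta$ and $\|(d_*-d_L,p_*-p_L)\|_{\mathcal Z}\le C\delta^2$, where $(d_L,p_L)\in\mathcal Z$ solves (2.3).*

### 2.2 Well-posedness and stability of the microscopic system

To obtain coordinates in the pores, we extend $d$ continuously to $\mathbb T$. Put

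$$
G=I+\nabla d,\quad A=\operatorname{cof}G,\quad u=v\circ\Phi,\quad p=q\circ\Phi,\quad \Sigma=2\varepsilon^2\operatorname{sym}(\nabla u\,G^{-1})-pI .
$$

The slip velocity $z=u-\partial_td$ vanishes on $\Gamma_\varepsilon$. The unknown is $U=(d,z,p)$. For data $\mathfrak D=(\ell,g,\varrho)$ we consider

$$
\begin{cases}
\displaystyle\int_{\Omega_s}W'(G):\nabla\varphi+\int_{\Omega_f}\Sigma A:\nabla\varphi=\ell(\varphi)\qquad\text{for all }\varphi\in H^1(\mathbb T),\\[2mm]
\displaystyle A:\nabla u=\partial_tg+\varrho\ \text{ in }\Omega_f,\qquad\int_{\Omega_f}(\det G-1-g)=0 .
\end{cases}\tag{2.4}
$$

We always require that $\int_{\Omega_f}\varrho=0$, that $\ell$ vanishes on constants, and that

$$
\ell(\varphi)=\int_{\Omega_s}\ell_s\cdot\varphi+\int_{\Omega_f}\ell_f\cdot\varphi+\int_{\Gamma_\varepsilon}\ell_\Gamma\cdot\varphi .
$$

By a change of variables, (1.1) is (2.4) with $\mathfrak D_b=(\varphi\mapsto\int_{\Omega_s}b_\varepsilon\cdot\varphi,\,0,\,0)$. The last condition in (2.4) then expresses conservation of the fluid volume.

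We next define the norms. For a function on $\Omega_s$ or $\Omega_f$, let

$$
|a|_l^2=\sum_{|\beta|\le l}\varepsilon^{2|\beta|}\|\partial^\beta a\|_{L^2}^2 ,
$$

with an index $s$ or $f$ when the domain is ambiguous. On the interface, let $|a|_\Gamma=\varepsilon^{3/2}\|a(\varepsilon\,\cdot)\|_{H^{3/2}(\varepsilon^{-1}\Gamma_\varepsilon)}$, defined with a periodic atlas. The trace theorem gives $|a|_\Gamma\lesssim|a|_2$ from either side. Further, set

$$
|\ell|_{-1}=\sup_{\|\nabla\varphi\|_{L^2(\mathbb T)}\le1}|\ell(\varphi)|,\qquad|\varrho|_*=\sup_{\|\nabla\psi\|_{L^2(\Omega_f)}\le1}\Big|\int_{\Omega_f}\varrho\psi\Big| .
$$

For a complex frequency $\lambda$, write $\langle\lambda\rangle=1+|\lambda|$ and

$$
w=\min\{\langle\lambda\rangle^{1/2},\varepsilon^{-1}\},\qquad w_+=\langle\lambda\rangle^{1/2}+\varepsilon\langle\lambda\rangle .
$$

These weights satisfy

$$
1\le w\le w_+\le2\langle\lambda\rangle,\qquad\varepsilon w\le1,\qquad w_+\le2(w+\varepsilon|\lambda|).\tag{2.5}
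$$

At frequency $\lambda$ we use

$$
\begin{aligned}
|U|_\lambda&=w|\nabla d|_{2,s}+w_+|\nabla d|_{2,f}+\varepsilon|\nabla z|_2+w|p|_2+|\nabla p|_1,\\
|\mathfrak D|_\lambda&=w\big(|\ell|_{-1}+\varepsilon|\ell_s|_1+|\ell_\Gamma|_\Gamma\big)+|\ell_f|_1+w_+|g|_2+|\varrho|_*+\varepsilon|\varrho|_2 .
\end{aligned}
$$

Let $D_ja=\varepsilon^{-1}(a(\cdot+\varepsilon e_j)-a)$, and let a hat denote the Fourier transform in time. Define

$$
\|U\|_{\mathcal X}^2=\sum_{|\alpha|\le2}\int_{\mathbb R}\langle\tau\rangle^2|D^\alpha\hat U(\tau)|_{i\tau}^2\,d\tau ,
$$

and define $\|\mathfrak D\|_{\mathcal Y}$ in the same way. For a single function and a weight $\mu\in\{1,w,w_+\}$, the norm $\|a\|_{\mu,l}$ is given by the same formula with $\mu(i\tau)|\cdot|_l$ in place of $|\cdot|_{i\tau}$.

The spaces $\mathcal X$ and $\mathcal Y$ consist of the elements of finite norm that vanish for $t<0$. In $\mathcal X$ we also require $d(t)\in H^1(\mathbb T)$, $\int_{\Omega_s}d=0$ and $z=0$ on $\Gamma_\varepsilon$. The subspace $\mathcal X_0$ consists of those $U$ for which $d$ is harmonic in $\Omega_f$.

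**Theorem 2.3.** *There are $r_0,C>0$ such that the following holds for every $\varepsilon$.*

*(i) If $\|\mathfrak D\|_{\mathcal Y}\le r_0/C$, then (2.4) has exactly one solution $U\in\mathcal X_0$ with $\|U\|_{\mathcal X}\le r_0$. It satisfies $\|U\|_{\mathcal X}\le C\|\mathfrak D\|_{\mathcal Y}$.*

*(ii) If $U,U'\in\mathcal X$ have norm at most $r_0$ and solve (2.4) with data $\mathfrak D,\mathfrak D'$, then*

$$
\|U-U'\|_{\mathcal X}\le C\big(\|\mathfrak D-\mathfrak D'\|_{\mathcal Y}+\varepsilon\|\Delta(d-d')|_{\Omega_f}\|_{w_+,1}\big).\tag{2.6}
$$

*Moreover, $\|\nabla d\|_{L^\infty}\le\frac12$ on this ball.*

The last bound makes $\Phi(t,\cdot)$ a bi-Lipschitz homeomorphism of $\mathbb T$. Thus no pore closes, and for $\mathfrak D=\mathfrak D_b$ we obtain a global strong solution of (1.1).

### 2.3 Derivation of the nonlinear Biot system

Let $\theta,\zeta,\pi$ now denote the functions of $(t,x,y)$ obtained by solving the cell problems with

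$$
(F,P,\xi)=(I+\nabla d_*,\,p_*,\,\nabla p_*)(t,x).
$$

For any such function, write $a^\varepsilon(t,x)=a(t,x,x/\varepsilon)$.

**Theorem 2.4.** *Assume (H1)–(H3). There are $\delta_0,C>0$ such that the following holds for all $\delta\le\delta_0$ and all $\varepsilon$. Theorem 2.3(i) applies to $\mathfrak D_b$, and the resulting solution of (1.1) satisfies*

$$
\begin{aligned}
\|d-d_*\|_{L^\infty(\mathbb R\times\mathbb T)}+\|\nabla d-\nabla d_*-(\nabla_y\theta)^\varepsilon\|_{L^\infty(\mathbb R\times\mathbb T)}&\le C\delta\varepsilon,\\
\|p-p_*\|_{L^\infty(\mathbb R\times\Omega_f)}+\|u-\partial_td_*-\zeta^\varepsilon\|_{L^2(\mathbb R;L^\infty(\Omega_f))}&\le C\delta\varepsilon,
\end{aligned}
$$

*where $(d_*,p_*)$ is the solution of (1.2) from Theorem 2.2.*

**Remark 2.5.** (i) Combined with Theorem 2.2, this gives $|d-d_L|+|p-p_L|\le C\delta(\delta+\varepsilon)$. Hence the linear Biot theory is valid without any relation between $\delta$ and $\varepsilon$. In particular, displacements need not be small compared with the pores.

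(ii) We have not tried to minimize the regularity required in (H3).

### 2.4 Notation

- We write $a\lesssim a'$ for $a\le Ca'$, with $C$ depending only on $Y_s$ and $W$.
- The $L^2$ norms on $\mathbb T$, $\Omega_s$ and $\Omega_f$ are $\|\cdot\|$, $\|\cdot\|_s$ and $\|\cdot\|_f$.
- We set $(\nabla u)_{ij}=\partial_ju_i$ and $e(u)=\operatorname{sym}\nabla u$. The divergence of a matrix is taken row by row.
- We use Piola's identity $\operatorname{div}A=0$, its consequence $A:\nabla u=\operatorname{div}(A^Tu)$, and $\partial_t\det G=A:\partial_tG$. On the interface, $A\nu$ involves only tangential derivatives of $\Phi$.
- We use the inequalities of Korn and Nečas and the Bogovskii operator on bounded Lipschitz domains. We also use the standard solvability and regularity theory for the Laplace, Stokes and Lamé systems on smooth domains [Cia88, Gal11].

## 3 Some preliminary estimates on the perforated domains

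For $\bullet\in\{s,f\}$, fix a bounded Lipschitz domain $Q_\bullet\subset E_\bullet$ that contains $E_\bullet\cap[-2,2]^3$. Since $E_\bullet$ is smooth and connected, a component of its intersection with a large ball transversal to $\partial E_\bullet$ will do. Fix also a smooth partition of unity $\chi_k=\chi(\cdot-k)$, $k\in\mathbb Z^3$, with $\operatorname{supp}\chi\subset(-1,1)^3$.

The first lemma is classical [OSY92, Tar80, All89]. We include a proof for the present geometry.

**Lemma 3.1.** *(i) Every vector field $v\in H^1(\Omega_\bullet)$ has an extension $\tilde v\in H^1(\mathbb T)$ with $\|\nabla\tilde v\|\lesssim\|e(v)\|_\bullet$. If $v$ has mean zero on $\Omega_\bullet$, then also $\|\tilde v\|\lesssim\|e(v)\|_\bullet$.*

*(ii) Every $z\in H^1_0(\Omega_f)$ satisfies $\|z\|_f\lesssim\varepsilon\|\nabla z\|_f$.*

*(iii) If $\varrho\in L^2(\Omega_f)$ has mean zero, there is $z\in H^1_0(\Omega_f)$ with $\operatorname{div}z=\varrho$ and*

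$$
\varepsilon\|\nabla z\|_f\lesssim|\varrho|_*+\varepsilon\|\varrho\|_f\lesssim\|\varrho\|_f .
$$

**Proof.** (i) Rescale to unit cells. Korn's inequality gives rigid motions $r_k$ with $\|v-r_k\|_{H^1(Q_\bullet+k)}\lesssim\|e(v)\|_{L^2(Q_\bullet+k)}$. Let $v_k\in H^1(\mathbb R^3)$ be a bounded extension of $v-r_k$, chosen periodically in $k$. Then $\tilde v=\sum_k\chi_k(r_k+v_k)$ extends $v$. On the cube $j+[0,1]^3$,

$$
e(\tilde v)=\sum_k\Big(\chi_ke(v_k)+\operatorname{sym}\big((v_k+r_k-r_j)\otimes\nabla\chi_k\big)\Big).
$$

For each $k$ that contributes, both $r_k$ and $r_j$ approximate $v$ on the part of this cube lying in $E_\bullet$. Equivalence of norms on rigid motions therefore bounds $r_k-r_j$ by the norms of $e(v)$ on the two patches. Sum over $j$ and use $\|\nabla\tilde v\|^2\le2\|e(\tilde v)\|^2$, which holds on the torus. The second claim follows from Poincaré's inequality on $\mathbb T$, since $|\Omega_\bullet|=|Y_\bullet|$.

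(ii) Extend $z$ by zero and apply Poincaré's inequality in each cell.

(iii) Solve $\Delta\psi=\varrho$ in $\Omega_f$ with homogeneous Neumann condition, so that $\|\nabla\psi\|_f=|\varrho|_*$. The functions $\varrho_k=\operatorname{div}(\chi_k(\cdot/\varepsilon)\nabla\psi)$ sum to $\varrho$. Each is supported in $\varepsilon(\overline{Q_f}+k)$ and has mean zero there. Applying the Bogovskii operator on each patch and summing gives

$$
\|\nabla z\|_f\lesssim\|\varrho\|_f+\varepsilon^{-1}\|\nabla\psi\|_f .
$$

Finally, $|\varrho|_*\lesssim\|\varrho\|_f$ by (i). ∎

For $\varphi\in H^1(\mathbb T)$, let $\mathcal H\varphi$ be the field that equals $\varphi$ on $\Gamma_\varepsilon$, is harmonic in $\Omega_f$, and solves $\operatorname{div}\mathbb C\nabla\mathcal H\varphi=0$ in $\Omega_s$. It describes the motion of the skeleton that is determined by the pore walls.

**Lemma 3.2 (Coercivity).** *For all $\varphi\in H^1(\mathbb T)$,*

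$$
\|\nabla\mathcal H\varphi\|\lesssim\|e(\varphi)\|_s,\qquad\varepsilon\|\nabla\varphi\|_f+\varepsilon\|\nabla\mathcal H\varphi\|+\|\varphi-\mathcal H\varphi\|_f\lesssim\varepsilon\|e(\varphi)\|_f .
$$

**Proof.** Let $\tilde\varphi$ be the extension of $\varphi|_{\Omega_\bullet}$ from Lemma 3.1(i). Among fields with the same trace, $\mathcal H\varphi$ minimizes the Dirichlet energy in $\Omega_f$ and the elastic energy in $\Omega_s$. By (H2) and Lemma 3.1(i),

$$
\|\nabla\mathcal H\varphi\|\lesssim\|\nabla\tilde\varphi\|\lesssim\|e(\varphi)\|_\bullet
$$

for either choice of $\bullet$. The remaining bounds follow from Lemma 3.1(i) and (ii). ∎

**Lemma 3.3.** *Let $\mu\in\{1,w,w_+\}$ and $l\in\{0,1,2\}$. On either phase,*

$$
\|a\|_{L^\infty}+\|\partial_ta\|_{L^2(\mathbb R;L^\infty)}\lesssim\|a\|_{1,2},\qquad\|aa'\|_{\mu,l}\lesssim\|a\|_{\mu,2}\|a'\|_{\mu,l}.
$$

*If $\Psi$ is analytic near $0$ and $\Psi(0)=0$, then $a\mapsto\Psi(a)$ is Lipschitz for $\|\cdot\|_{\mu,2}$ on a small ball. The radius and the Lipschitz constant do not depend on $\varepsilon$. If also $\Psi'(0)=0$, the Lipschitz constant on the ball of radius $r$ is $O(r)$.*

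**Proof.** Let $N=1/\varepsilon$. For $k\in(\mathbb Z/N\mathbb Z)^3$, put $\langle k\rangle=1+\operatorname{dist}(k,N\mathbb Z^3)$ and

$$
a_k(y)=\varepsilon^3\sum_{j\in(\mathbb Z/N\mathbb Z)^3}a(\varepsilon(j+y))e^{-2\pi i\varepsilon k\cdot j},\qquad y\in Q_\bullet .
$$

By Parseval's identity,

$$
[a]_l^2:=\sum_{|\alpha|\le2}|D^\alpha a|_l^2\approx\sum_k\langle k\rangle^4\|a_k\|_{H^l(Q_\bullet)}^2 .
$$

Products become convolutions in $k$. We have $\sum_k\langle k\rangle^{-4}\lesssim1$ and $\langle k\rangle^2\lesssim\langle k'\rangle^2+\langle k-k'\rangle^2$. On $Q_\bullet$ we have $H^2\cdot H^l\subset H^l$ and $H^2\subset L^\infty$. Young's inequality gives $[aa']_l\lesssim[a]_2[a']_l$, and the Cauchy–Schwarz inequality gives $\|a\|_{L^\infty}\lesssim[a]_2$.

Now repeat the argument in $\tau$. The weight $\tilde\mu=\langle\tau\rangle\mu(i\tau)$ increases with $|\tau|$ and satisfies $\tilde\mu(2\tau)\le4\tilde\mu(\tau)$. Hence $\tilde\mu(\tau)\lesssim\tilde\mu(\tau')+\tilde\mu(\tau-\tau')$. Since also $\int\tilde\mu^{-2}\lesssim1$, the stated inequalities follow. The claims on $\Psi$ follow by summing its power series. ∎

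A *profile* is a function $a(t,x,y)$ in $\mathcal P=H^6(\mathbb R\times\mathbb T;H^4(Y_\bullet))$, given on one or both phases. This space is an algebra.

**Lemma 3.4.** *(i) We have $\|a^\varepsilon\|_{w_+,2}\lesssim\|a\|_{\mathcal P}$.*

*(ii) If $a$ is given on both phases and $\int_{\mathbb T}a\,dy=0$, then for $|\alpha|\le2$,*

$$
\|D^\alpha a^\varepsilon\|_{H^2(\mathbb R;H^1(\mathbb T)^*)}\lesssim\varepsilon\|a\|_{\mathcal P}.
$$

**Proof.** The differences $D_j$ act only on the slow variable $x$ of a profile. Since $w_+\le2\langle\lambda\rangle$, the norm in (i) involves at most six derivatives in $(t,x)$ and two in $y$. It remains to use $H^4(Y_\bullet)\subset C^2(\overline{Y_\bullet})$.

For (ii), let $R=\nabla_y\Delta_y^{-1}a$, which belongs to $H^6(\mathbb R\times\mathbb T;C(\mathbb T))$. Then $a^\varepsilon=\varepsilon\operatorname{div}R^\varepsilon-\varepsilon(\operatorname{div}_xR)^\varepsilon$. Apply $\partial_t^jD^\alpha$ with $j\le2$ and integrate by parts. ∎

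## 4 Well-posedness of the Biot system

**Proof of Lemma 2.1.** **Step 1:** *Solvability.* The vector $A_0\nu$ can be computed from the solid side, and $\int_\Gamma A_0\nu=0$. Hence

$$
(F,P,\theta)\mapsto\big(\operatorname{div}_yW'(G_0),\ W'(G_0)\nu+PA_0\nu\big)
$$

is analytic near $(I,0,0)$, for $\theta\in H^6(Y_s)$ of mean zero, with values in

$$
\Big\{(a,h)\in H^4(Y_s)\times H^{9/2}(\Gamma):\int_{Y_s}a=\int_\Gamma h\Big\}.
$$

Its derivative in $\theta$ at $(I,0,0)$ is the traction problem for $\mathbb C$. This is an isomorphism, by Lemma 3.1(i) with $\varepsilon=1$ and elliptic regularity. The analytic implicit function theorem gives $\theta$. Its harmonic extension lies in $H^6(Y_f)$.

The operator $(\zeta,\pi)\mapsto(\operatorname{div}_yT_1,A_0:\nabla_y\zeta)$ depends analytically on $G_0\in H^5(Y_f)$, and its second component has mean zero. For $G_0=I$ it is the Stokes isomorphism. This proves (i).

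**Step 2:** *Proof of (ii).* By (2.1) and Piola's identity, $T_0$ is divergence free in each phase and $T_0\nu$ is continuous across $\Gamma$. Thus $\int_{\mathbb T}T_0:\nabla_y\psi=0$ for all $\psi\in H^1(\mathbb T)$. The variation of $\theta$ therefore does not contribute to the derivatives of $\mathcal G$, and the two formulas follow.

**Step 3:** *Proof of (iii).* Let $\theta_H$ be the derivative of $\theta$ at $(I,0)$ with respect to $F$ in the direction $H$, and let $\theta_P$ be the derivative with respect to $P$. For all $\psi\in H^1(\mathbb T)$,

$$
\int_{Y_s}\mathbb C(H+\nabla\theta_H):\nabla\psi=0,\qquad\int_{Y_s}\mathbb C\nabla\theta_P:\nabla\psi=\int_{Y_f}\operatorname{div}\psi .
$$

The last functional is nonzero, so $c_*=\int_{Y_s}\mathbb C\nabla\theta_P:\nabla\theta_P>0$. Also

$$
\mathbb C_*H:H=\int_{Y_s}\mathbb C(H+\nabla\theta_H):(H+\nabla\theta_H)\gtrsim\min_\psi\|\operatorname{sym}H+e(\psi)\|_{L^2(Y_s)}^2 .
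$$

The minimum is attained, by Korn's inequality, and is a quadratic form in $\operatorname{sym}H$. If it vanishes, then $Hy+\psi$ is a rigid motion on the connected set $E_s$. Periodicity of $\psi$ then forces $\operatorname{sym}H=0$.

Finally, testing (2.2) gives $\xi'\cdot\mathcal K_*\xi=2\int_{Y_f}e(\zeta_\xi):e(\zeta_{\xi'})$. If $\xi\cdot\mathcal K_*\xi=0$, then $\zeta_\xi=0$, so $\pi+\xi\cdot y$ is constant on $E_f$. Since $\pi$ is periodic, $\xi=0$. ∎

**Proof of Theorem 2.2.** Write

$$
\partial_F\mathcal G=\mathbb C_*\nabla d_*-\alpha_*p_*+H,\qquad m=|Y_f|+\alpha_*:\nabla d_*+c_*p_*+g,\qquad j=(\mathcal K-\mathcal K_*)\nabla p_* .
$$

With $H'=H+|Y_s|\nabla\Delta^{-1}b$, the system (1.2) becomes

$$
-\operatorname{div}(\mathbb C_*\nabla d_*-\alpha_*p_*)=\operatorname{div}H',\qquad\partial_t(\alpha_*:\nabla d_*+c_*p_*+g)=\operatorname{div}(\mathcal K_*\nabla p_*+j).
$$

First regard $H',g,j$ as given. Take the Laplace transform in time, with $\operatorname{Re}\lambda\ge0$, and consider a spatial mode $n\in2\pi\mathbb Z^3\setminus\{0\}$. The first equation determines $\hat d_*$ and gives

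$$
|n||\hat d_*|\lesssim|\hat H'|+|\hat p_*|,\qquad\alpha_*:\widehat{\nabla d_*}=\kappa(n)\hat p_*+O(|\hat H'|),
$$

where $\kappa(n)\ge0$. The second equation then reads

$$
\big(\lambda(c_*+\kappa(n))+\mathcal K_*n\cdot n\big)\hat p_*=\lambda\,O(|\hat g|+|\hat H'|)+in\cdot\hat j .
$$

The factor on the left has modulus $\gtrsim|\lambda|+|n|^2$. Therefore

$$
\langle\lambda\rangle^{1/2}(|n||\hat d_*|+|\hat p_*|)+|n||\hat p_*|\lesssim\langle\lambda\rangle^{1/2}(|\hat g|+|\hat H'|)+|\hat j| .
$$

For $n=0$, the equation and the state of rest give $c_*\hat p_*=-\hat g$, and the same bound holds. The multipliers are holomorphic for $\operatorname{Re}\lambda>0$, so they preserve support in $t\ge0$. Hence the linear problem is uniquely solvable in $\mathcal Z$, with

$$
\|(d_*,p_*)\|_{\mathcal Z}\lesssim\|\langle\partial_t\rangle^{1/2}(H',g)\|_{H^{11}}+\|j\|_{H^{11}} .
$$

Both $H^{11}$ and $\langle\partial_t\rangle^{-1/2}H^{11}$ are algebras, by the convolution argument of Lemma 3.3. The terms $H,g,j$ are analytic and at least quadratic in $(d_*,p_*)$. The contraction principle gives existence, uniqueness and the bound $C\delta$. Applying the linear estimate to $(d_*-d_L,p_*-p_L)$ gives the bound $C\delta^2$. ∎

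## 5 Uniform stability of the microscopic system

### 5.1 Stability estimate for the linearized system

Fix $\lambda$ with $\operatorname{Re}\lambda\ge0$. For complex-valued $U=(d,z,p)$, put $u=\lambda d+z$ and consider

$$
\begin{cases}
\displaystyle\int_{\Omega_s}\mathbb C\nabla d:\nabla\varphi+\int_{\Omega_f}\big(2\varepsilon^2e(u)-pI\big):\nabla\varphi=\ell(\varphi)\qquad\text{for all }\varphi\in H^1(\mathbb T),\\[2mm]
\displaystyle\operatorname{div}u=\lambda g+\varrho\ \text{ in }\Omega_f,\qquad\int_{\Omega_f}(\operatorname{div}d-g)=0 .
\end{cases}\tag{5.1}
$$

As before, $d\in H^1(\mathbb T)$, $\int_{\Omega_s}d=0$, and $z=0$ on $\Gamma_\varepsilon$.

**Proposition 5.1.** *If $|\mathfrak D|_\lambda<\infty$, then (5.1) has a unique solution with $|U|_\lambda<\infty$ and $d$ harmonic in $\Omega_f$. It satisfies $|U|_\lambda\lesssim|\mathfrak D|_\lambda$, uniformly in $\varepsilon$ and $\lambda$.*

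**Proof.** Let $M=|\mathfrak D|_\lambda$. Steps 1–5 prove the estimate for a given solution. Step 6 proves existence.

**Step 1:** *Splitting.* Let $d^\circ=d-\mathcal Hd$. It vanishes in $\Omega_f$ and belongs to $H^1_0(\Omega_s)$. It is orthogonal to every $\mathcal H\varphi$ for the elastic form on $\Omega_s$. Testing (5.1) with $\overline{d^\circ}$ therefore gives

$$
\|\nabla d^\circ\|\lesssim|\ell|_{-1}\le M/w .
$$

Extend $g$ to $\Omega_s$ by the constant that makes its mean on $\mathbb T$ zero. Let $\eta$ equal $\nabla\Delta^{-1}g$ in $\Omega_f$ and $\mathcal H\nabla\Delta^{-1}g$ in $\Omega_s$. Then

$$
\operatorname{div}\eta=g\ \text{ in }\Omega_f,\qquad\|\nabla\eta\|+\|\nabla\mathcal H\eta\|\lesssim\|g\|_f\le M/w_+ .
$$

Lemma 3.1(iii) provides $z_1\in H^1_0(\Omega_f)$ with $\operatorname{div}z_1=\varrho$ and $\varepsilon\|\nabla z_1\|_f\lesssim M$. Set

$$
\tilde d=\mathcal H(d-\eta),\qquad\tilde u=u-\lambda\eta-z_1 .
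$$

Then $d=\tilde d+\mathcal H\eta+d^\circ$ and $\operatorname{div}\tilde u=0$. On $\Gamma_\varepsilon$ we have $\tilde u=\lambda\tilde d$.

**Step 2:** *The energy estimate.* Let $\varphi=\lambda\tilde d$ in $\Omega_s$ and $\varphi=\tilde u$ in $\Omega_f$, so that $\mathcal H\varphi=\lambda\tilde d$. Test (5.1) with $\overline\varphi$. The pressure and $d^\circ$ drop out, and we obtain

$$
\begin{aligned}
\overline\lambda\int_{\Omega_s}\mathbb C\nabla\tilde d:\overline{\nabla\tilde d}+2\varepsilon^2\|e(\tilde u)\|_f^2
={}&\ell\big(\overline{\lambda\tilde d}\big)+\int_{\Omega_f}\ell_f\cdot\overline{(\tilde u-\lambda\tilde d)}\\
&-\int_{\Omega_s}\mathbb C\nabla\eta:\overline{\lambda\nabla\tilde d}-2\varepsilon^2\int_{\Omega_f}e(\lambda\eta+z_1):\overline{e(\tilde u)} .
\end{aligned}\tag{5.2}
$$

Define $\mathcal E^2=|\lambda|\|\nabla\tilde d\|^2+\varepsilon^2\|e(\tilde u)\|_f^2$. Since $\operatorname{Re}\lambda\ge0$, Lemma 3.2 shows that the left side of (5.2) has modulus $\gtrsim\mathcal E^2$. The same lemma gives

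$$
\varepsilon\|\nabla\tilde u\|_f+\varepsilon|\lambda|\|\nabla\tilde d\|+\|\tilde u-\lambda\tilde d\|_f\lesssim\mathcal E .
$$

In particular,

$$
|\lambda|\|\nabla\tilde d\|\lesssim\min\{|\lambda|^{1/2},\varepsilon^{-1}\}\,\mathcal E\le w\mathcal E .
$$

Up to a constant, the right side of (5.2) is thus bounded by

$$
\big(w|\ell|_{-1}+\|\ell_f\|_f+w\|\nabla\eta\|+\varepsilon|\lambda|\|\nabla\eta\|+\varepsilon\|\nabla z_1\|_f\big)\mathcal E\lesssim M\mathcal E .
$$

Hence $\mathcal E\lesssim M$, and therefore

$$
(|\lambda|^{1/2}+\varepsilon|\lambda|)\|\nabla\tilde d\|+\varepsilon\|\nabla u\|_f\lesssim M.\tag{5.3}
$$

**Step 3:** *Low frequencies.* By the last condition in (5.1), $\operatorname{div}\tilde d$ has mean zero on $\Omega_f$. Choose $z_2\in H^1_0(\Omega_f)$ with

$$
\operatorname{div}z_2=\operatorname{div}\tilde d\ \text{ in }\Omega_f,\qquad\|z_2\|_f+\varepsilon\|\nabla z_2\|_f\lesssim\|\nabla\tilde d\| .
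$$

Test (5.1) with the conjugate of $\tilde d-z_2$. The pressure again drops out, so

$$
\|\nabla\tilde d\|^2\lesssim\big(|\ell|_{-1}+\|\ell_f\|_f+\|\nabla\eta\|+\varepsilon\|\nabla u\|_f\big)\|\nabla\tilde d\|\lesssim M\|\nabla\tilde d\| .
$$

Together with (5.3), this gives $w_+\|\nabla\tilde d\|\lesssim M$. By Step 1,

$$
w\|\nabla d\|_s+w_+\|\nabla d\|_f+\varepsilon\|\nabla u\|_f\lesssim M.\tag{5.4}
$$

**Step 4:** *The pressure.* As in Step 1, there is $\varphi\in H^1(\mathbb T)$ with $\operatorname{div}\varphi=\overline p$ in $\Omega_f$ and $\|\nabla\varphi\|\lesssim\|p\|_f$. Test with it and use $\varepsilon w\le1$. This yields

$$
w\|p\|_f\lesssim w\big(\|\nabla d\|_s+\varepsilon^2\|\nabla u\|_f+|\ell|_{-1}\big)\lesssim M.\tag{5.5}
$$

**Step 5:** *Regularity on the pore scale.* Work in the variable $y=x/\varepsilon$. Let $B\Subset B'$ be balls centered on $\partial E_s$ as in Lemma A.1. Let $c$ be the mean of $d(\varepsilon\cdot)$ on $\partial E_s\cap B'$, and let $c'$ be the mean of $p(\varepsilon\cdot)$ on $E_f\cap B'$. Define

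$$
\mathsf d=\frac w\varepsilon\big(d(\varepsilon\cdot)-c\big),\qquad\mathsf u=u(\varepsilon\cdot)-\lambda c,\qquad\mathsf p=\frac1\varepsilon\big(p(\varepsilon\cdot)-c'\big).
$$

These functions solve (A.1) with $\gamma=\varepsilon w$ and the following data, evaluated at $\varepsilon y$:

$$
F_1=\varepsilon w\ell_s,\qquad F_2=\ell_f,\qquad F_3=\varepsilon(\lambda g+\varrho),\qquad h=w(\ell_\Gamma-c'\nu).
$$

On the interface, $\mathsf u=\kappa\mathsf d$ with $\kappa=\lambda\varepsilon/w$. If $|\kappa|\le1$, take $(\alpha,\beta)=(1,\kappa)$. If $|\kappa|>1$, then necessarily $w=1/\varepsilon$. In that case $\gamma=1$, and we take $(\alpha,\beta)=(1/\kappa,1)$. In both cases Lemma A.1 applies.

Both $\mathsf d$ and $\mathsf u$ have mean zero on $\partial E_s\cap B'$, so their $L^2$ norms are bounded by those of their gradients. Nečas' inequality bounds the $L^2$ norm of $\mathsf p$ by those of $\nabla\mathsf u$ and $F_2$. Also $|c'|\lesssim\|p(\varepsilon\cdot)\|_{L^2(E_f\cap B')}$. On balls contained in one phase, use the interior estimates after subtracting means in the same way.

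Sum these estimates over a periodic covering and use (5.4) and (5.5). We obtain

$$
w|\nabla d|_{2,s}+\varepsilon|\nabla u|_2+|\nabla p|_1\lesssim M .
$$

Consequently $w|p|_2\lesssim w\|p\|_f+\varepsilon w|\nabla p|_1\lesssim M$.

In $\Omega_f$ the function $d$ is harmonic. Its boundary values are those of $d|_{\Omega_s}$, and those of $\lambda d$ agree with those of $u$. The local estimates for the Dirichlet problem therefore give

$$
|\nabla d|_{2,f}\lesssim\|\nabla d\|_f+|\nabla d|_{2,s},\qquad|\lambda||\nabla d|_{2,f}\lesssim|\lambda|\|\nabla d\|_f+|\nabla u|_2 .
$$

By (2.5) and (5.4), $w_+|\nabla d|_{2,f}\lesssim M$. Finally, $z=u-\lambda d$ gives $\varepsilon|\nabla z|_2\lesssim M$. This proves the estimate.

**Step 6:** *Existence.* Fix $\varepsilon$. Let $L_\lambda$ map $U$, with $d$ harmonic in $\Omega_f$, to the triple consisting of

- the functional on the left of the first line of (5.1),
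- the mean-free part of $\operatorname{div}u$,
- the number $\int_{\Omega_f}\operatorname{div}d$.

This is a bounded operator between Banach spaces that do not depend on $\lambda$, and it is affine in $\lambda$. Apply the estimate with $g$ equal to the mean of $\operatorname{div}d$ on $\Omega_f$. It shows that $L_\lambda$ is bounded below, locally uniformly in $\operatorname{Re}\lambda\ge0$.

For $\lambda=0$ the problem decouples. The Stokes problem with $u=0$ on $\Gamma_\varepsilon$ determines $u$, and determines $p$ up to a constant. The traction problem in $\Omega_s$ is then solvable, since its data vanish on constants, and determines $d$. Changing the constant in $p$ changes only the third component of $L_0U$. It does change that component, because $L_0$ is injective. Thus $L_0$ is onto.

By the method of continuity, every $L_\lambda$ is invertible. This solves (5.1). ∎

### 5.2 Adaptation to the nonlinear system: proof of Theorem 2.3

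**Step 1:** *The time-dependent linear problem.* Consider (5.1) with $\lambda$ replaced by $\partial_t$. The differences $D^\alpha$ commute with this problem. Proposition 5.1 with $\lambda=i\tau$ therefore defines a solution operator $S$ with $\|S\mathfrak D\|_{\mathcal X}\lesssim\|\mathfrak D\|_{\mathcal Y}$.

For fixed $\varepsilon$, the inverse $L_\lambda^{-1}$ is holomorphic and polynomially bounded on $\operatorname{Re}\lambda\ge0$. By the Paley–Wiener theorem, $S$ preserves support in $t\ge0$. By uniqueness it maps real data to real solutions. Hence $S:\mathcal Y\to\mathcal X_0$.

Now let $U\in\mathcal X$ be any solution of the linear problem, with $d$ not necessarily harmonic in $\Omega_f$. Let $d_1\in H^1_0(\Omega_f)$ solve $\Delta d_1=\Delta d$. Lemma 3.1(ii) and local regularity give $|\nabla d_1|_2\lesssim\varepsilon|\Delta d|_{1,f}$.

The triple $(d-d_1,z+\partial_td_1,p)$ belongs to $\mathcal X_0$. It has the same $u$, the same $d|_{\Omega_s}$ and the same value of $\int_{\Omega_f}\operatorname{div}d$ as $U$. It therefore equals $S\mathfrak D$, and

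$$
\|U\|_{\mathcal X}\lesssim\|\mathfrak D\|_{\mathcal Y}+\varepsilon\|\Delta d|_{\Omega_f}\|_{w_+,1}.\tag{5.6}
$$

**Step 2:** *Reformulation.* We have $A:\nabla u=\partial_t\det G+A:\nabla z$. Thus (2.4) is the linear problem with data $\mathfrak D+\mathcal N(U)$, where $\mathcal N(U)=(\ell^N,g^N,\varrho^N)$ is given by

$$
\ell^N(\varphi)=\int_{\Omega_s}H:\nabla\varphi+\int_{\Omega_f}K:\nabla\varphi,\qquad g^N=1+\operatorname{div}d-\det G,\qquad\varrho^N=\operatorname{div}\big((I-A)^Tz\big),
$$

with

$$
H=\mathbb C\nabla d-W'(G),\qquad K=\varepsilon K_1+p(A-I),\qquad K_1=2\varepsilon\big(e(u)-\operatorname{sym}(\nabla u\,G^{-1})A\big).
$$

**Step 3:** *Proof that, for small $r$ and $\|U\|_{\mathcal X},\|U'\|_{\mathcal X}\le r$,*

$$
\|\mathcal N(U)-\mathcal N(U')\|_{\mathcal Y}\lesssim r\|U-U'\|_{\mathcal X}.\tag{5.7}
$$

By (2.5) and Lemma 3.1(ii),

$$
\varepsilon\|\nabla u\|_{1,2}+\|z\|_{1,2}\lesssim\|U\|_{\mathcal X}.
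$$

The terms $H$ and $g^N$ are analytic in $\nabla d$ and vanish to second order. The term $K_1$ is $\varepsilon\nabla u$ times an analytic function of $\nabla d$ that vanishes at $0$. Lemma 3.3 therefore bounds each of

$$
\|H\|_{w,2},\quad\|g^N\|_{w_+,2},\quad\|K_1\|_{1,2},\quad\|p(A-I)\|_{w,2},\quad\|(A-I)\nabla p\|_{1,1}
$$

by $C\|U\|_{\mathcal X}^2$. Since $\varepsilon w\le1$, the same bound holds for $\|K\|_{w,2}$.

The densities of $\ell^N$ are

$$
\ell^N_s=-\operatorname{div}H,\qquad\ell^N_\Gamma=(H-K)\nu,\qquad\ell^N_f=-\varepsilon\operatorname{div}K_1-(A-I)\nabla p .
$$

The last formula uses Piola's identity. It is essential here, because a derivative falling on $A$ would cost a factor $1/\varepsilon$. For each frequency and each difference $D^\alpha$,

$$
|\ell^N|_{-1}+\varepsilon|\ell^N_s|_1+|\ell^N_\Gamma|_\Gamma\lesssim|H|_2+|K|_2,\qquad|\ell^N_f|_1\lesssim|K_1|_2+|(A-I)\nabla p|_1 .
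$$

Since $z$ vanishes on $\Gamma_\varepsilon$, the function $\varrho^N$ has mean zero, and $|\varrho^N|_*\le\|(I-A)^Tz\|_f$. Piola's identity also gives $\varepsilon\varrho^N=(I-A):\varepsilon\nabla z$. Lemma 3.3 bounds both products in $\|\cdot\|_{1,2}$.

Altogether $\|\mathcal N(U)\|_{\mathcal Y}\lesssim\|U\|_{\mathcal X}^2$. Applying the same product estimates to differences, together with the Lipschitz bounds of Lemma 3.3, gives (5.7).

**Step 4:** *Conclusion.* For small $r_0$ and $\|\mathfrak D\|_{\mathcal Y}\le r_0/C$, the map $U\mapsto S(\mathfrak D+\mathcal N(U))$ is a contraction on the ball of radius $r_0$ in $\mathcal X_0$. This proves (i). For (ii), apply (5.6) to $U-U'$ and absorb the nonlinear terms using (5.7). The bound on $\nabla d$ follows from Lemma 3.3. ∎

## 6 Derivation of the nonlinear Biot system

**Proof of Theorem 2.4.** By (H3) and Lemma 3.1(i), $\|\mathfrak D_b\|_{\mathcal Y}\lesssim\delta$. For small $\delta$, Theorem 2.3(i) therefore provides the solution $U$. We construct an approximate solution and compare it with $U$ through (2.6).

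**Step 1:** *The approximate solution.* By Lemma 2.1 and Theorem 2.2, the profiles $\theta$ and $\zeta$ have norm $\lesssim\delta$ in $H^{11}(\mathbb R\times\mathbb T;H^6(Y_\bullet))$. The same holds for $\pi$ with $H^5$ in place of $H^6$. Define

$$
\bar d=d_*+\varepsilon\theta^\varepsilon-c(t),\qquad\bar z=\zeta^\varepsilon,\qquad\bar p=p_*+\varepsilon\pi^\varepsilon,\qquad\bar u=\partial_t\bar d+\bar z .
$$

In this section a bar marks the approximate solution. The vector $c(t)$ is chosen so that $\int_{\Omega_s}\bar d=0$. Applying Lemma 3.4(ii) to $(\mathbf 1_{Y_s}-|Y_s|)d_*$ gives $\|c\|_{H^2(\mathbb R)}\lesssim\delta\varepsilon$.

We write $O(\delta)$ for any function $a^\varepsilon$ whose profile, which may depend on $\varepsilon$, satisfies $\|a\|_{\mathcal P}\lesssim\delta$. By Lemma 3.4(i), such a function has norm $\lesssim\delta$ in $\|\cdot\|_{w_+,2}$. Hence $\varepsilon\nabla a^\varepsilon$ has norm $\lesssim\delta$ in $\|\cdot\|_{w_+,1}$.

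It follows that $\bar U=(\bar d,\bar z,\bar p)\in\mathcal X$ and $\|\bar U\|_{\mathcal X}\lesssim\delta$. Since $\Delta_y\theta=0$ in $Y_f$, we have $\Delta\bar d=O(\delta)$ in $\Omega_f$. Thus

$$
\varepsilon\|\Delta\bar d|_{\Omega_f}\|_{w_+,1}\lesssim\delta\varepsilon.\tag{6.1}
$$

Furthermore,

$$
\bar G=G_0^\varepsilon+\varepsilon(\nabla_x\theta)^\varepsilon,\qquad\bar A=A_0^\varepsilon+\varepsilon A_1^\varepsilon,\qquad\varepsilon\nabla\bar u=(\nabla_y\zeta)^\varepsilon+\varepsilon O(\delta),
$$

for a profile $A_1$ of norm $\lesssim\delta$. Taylor's formula gives

$$
W'(\bar G)=T_0^\varepsilon+\varepsilon O(\delta)\quad\text{in }\Omega_s,\tag{6.2}
$$

$$
\bar\Sigma\bar A=-p_*\bar A+\varepsilon T_1^\varepsilon+\varepsilon^2O(\delta)=T_0^\varepsilon+\varepsilon O(\delta)\quad\text{in }\Omega_f.\tag{6.3}
$$

Define $(\ell,g,\varrho)$ by requiring that $\bar U$ solves (2.4) with data $\mathfrak D_b+(\ell,g,\varrho)$, where $g$ is constant in space. Explicitly,

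$$
g=\frac1{|\Omega_f|}\int_{\Omega_f}(\det\bar G-1),\qquad\varrho=\bar A:\nabla\bar u-\partial_tg .
$$

Then $\varrho$ has mean zero, and $\ell$ vanishes on constants. We claim that

$$
\|(\ell,g,\varrho)\|_{\mathcal Y}\lesssim\delta\varepsilon.\tag{6.4}
$$

Since $w\le w_+\le2\langle\lambda\rangle$, it suffices to bound each weighted term, and its differences $D^\alpha$ with $|\alpha|\le2$, in $H^2$ with respect to time.

**Step 2:** *The local balance of forces.* In the solid, $\operatorname{div}_yT_0=0$. By (6.2),

$$
\ell_s=-(\operatorname{div}_xT_0)^\varepsilon-b_\varepsilon+\varepsilon\operatorname{div}O(\delta),
$$

so $\varepsilon\|\ell_s\|_{w,1}\lesssim\delta\varepsilon$.

The vector $T_0\nu$ is continuous across $\Gamma$. Hence (6.2) and (6.3) show that $\ell_\Gamma$ is the difference of two traces of the form $\varepsilon O(\delta)\nu$, and it obeys the required bound.

In the fluid, (6.3), Piola's identity and (2.2) give

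$$
\begin{aligned}
\ell_f&=\bar A\nabla p_*-(\operatorname{div}_yT_1)^\varepsilon+\varepsilon O(\delta)+\varepsilon^2\operatorname{div}O(\delta)\\
&=\varepsilon O(\delta)+\varepsilon^2\operatorname{div}O(\delta).
\end{aligned}
$$

Hence $\|\ell_f\|_{1,1}\lesssim\delta\varepsilon$.

**Step 3:** *The global balance of forces.* Because $\ell$ vanishes on constants, we may restrict to test functions with $\int_{\Omega_s}\varphi=0$. For these, $\|\varphi\|_{H^1(\mathbb T)}\lesssim\|\nabla\varphi\|$, and $b_\varepsilon$ can be replaced by $b$.

In the sense of distributions on $\mathbb T$, we have $\operatorname{div}T_0^\varepsilon=(\operatorname{div}_xT_0)^\varepsilon$. Therefore

$$
\ell(\varphi)=-\int_{\mathbb T}a^\varepsilon\cdot\varphi+\varepsilon\int_{\mathbb T}O(\delta):\nabla\varphi,\qquad a=\operatorname{div}_xT_0+\mathbf 1_{Y_s}b .
$$

By Lemma 2.1(ii) and the first equation of (1.2),

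$$
\int_{\mathbb T}a\,dy=\operatorname{div}\partial_F\mathcal G+|Y_s|b=0 .
$$

Lemma 3.4(ii) now bounds the contribution of $|\ell|_{-1}$ to (6.4) by $C\delta\varepsilon$.

**Step 4:** *The balance of mass.* The second equation of (1.2) implies $\int_{\mathbb T}m\,dx=|Y_f|$ for all times. Hence

$$
|\Omega_f|\,g=\int_{\mathbb T}\big(\mathbf 1_{Y_f}(\det G_0-1)-m+|Y_f|\big)^\varepsilon dx+\varepsilon\int_{\Omega_f}O(\delta).
$$

The profile in the first integral has zero mean in $y$. Lemma 3.4(ii), with the test function $1$, gives $\|g\|_{H^2(\mathbb R)}\lesssim\delta\varepsilon$.

Next, $\operatorname{div}_y(A_0^T\zeta)=0$ by (2.2). It follows that

$$
\bar A:\nabla\bar u=\partial_t\det\bar G+\operatorname{div}(\bar A^T\bar z)=\varrho_0^\varepsilon+\varepsilon O(\delta)+\varepsilon\operatorname{div}\big((A_1^T\zeta)^\varepsilon\big),\tag{6.5}
$$

where $\varrho_0=\partial_t\det G_0+\operatorname{div}_x(A_0^T\zeta)$. All terms on the right of (6.5) are $O(\delta)$. Hence $\varepsilon\|\varrho\|_{1,2}\lesssim\delta\varepsilon$.

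To estimate $|\varrho|_*$, take $\psi\in H^1(\Omega_f)$. We may assume that it has mean zero, so that $\partial_tg$ does not contribute. Extend $\psi$ by Lemma 3.1(i), with $\|\psi\|_{H^1(\mathbb T)}\lesssim\|\nabla\psi\|_f$. Since $\zeta$ vanishes on $\Gamma$, (6.5) yields

$$
\int_{\Omega_f}\varrho\psi=\int_{\mathbb T}(\mathbf 1_{Y_f}\varrho_0)^\varepsilon\psi+\varepsilon\int_{\Omega_f}O(\delta)\psi-\varepsilon\int_{\Omega_f}(A_1^T\zeta)^\varepsilon\cdot\nabla\psi .
$$

By the second equation of (1.2),

$$
\int_{Y_f}\varrho_0\,dy=\partial_tm-\operatorname{div}(\mathcal K\nabla p_*)=0 .
$$

Lemma 3.4(ii) therefore applies to the first integral. The same computation holds after applying $\partial_t^jD^\alpha$ to (6.5). This completes the proof of (6.4).

**Step 5:** *Conclusion.* Inserting (6.1) and (6.4) into (2.6) gives

$$
\|U-\bar U\|_{\mathcal X}\lesssim\delta\varepsilon .
$$

By Lemmas 3.3 and 3.1(ii), the functions $\nabla(d-\bar d)$, $p-\bar p$ and $z-\bar z$ are bounded by $C\delta\varepsilon$ in $L^\infty$. Moreover, $\partial_t\nabla(d-\bar d)$ and $z-\bar z$ obey this bound in $L^2(\mathbb R;L^\infty)$.

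Since $d-\bar d$ has mean zero on $\Omega_s$, the bounds on its gradient carry over to $d-\bar d$ and $\partial_t(d-\bar d)$. The remaining terms $\varepsilon\theta^\varepsilon$, $\varepsilon\partial_t\theta^\varepsilon$, $\varepsilon(\nabla_x\theta)^\varepsilon$, $\varepsilon\pi^\varepsilon$, $c$ and $\partial_tc$ are of order $\delta\varepsilon$ in the respective norms. This proves the theorem. ∎

## Appendix A: A uniform estimate for the transmission problem

Consider the system

$$
\begin{cases}
-\operatorname{div}\mathbb C\nabla\mathsf d=F_1&\text{in }E_s\cap B',\\
-\operatorname{div}(2e(\mathsf u)-\mathsf pI)=F_2,\quad\operatorname{div}\mathsf u=F_3&\text{in }E_f\cap B',\\
\alpha\mathsf u=\beta\mathsf d,\quad(\mathbb C\nabla\mathsf d)\nu-\gamma(2e(\mathsf u)-\mathsf pI)\nu=h&\text{on }\partial E_s\cap B' .
\end{cases}\tag{A.1}
$$

The parameters $(\alpha,\beta,\gamma)$ range over the compact set

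$$
\Pi=\{(1,\kappa,\gamma):\kappa\in\mathbb D_+,\ 0\le\gamma\le1\}\cup\{(\kappa,1,1):\kappa\in\mathbb D_+\},
$$

where $\mathbb D_+=\{\kappa:|\kappa|\le1,\ \operatorname{Re}\kappa\ge0\}$.

**Lemma A.1.** *Every point of $\partial E_s$ is the center of balls $B\Subset B'$ such that both sets $E_\bullet\cap B'$ are Lipschitz domains and the following holds, uniformly on $\Pi$. Every solution of (A.1) in $H^3\times H^3\times H^2$ satisfies*

$$
\begin{aligned}
\|\mathsf d\|_{H^3(B)}+\|\mathsf u\|_{H^3(B)}+\|\mathsf p\|_{H^2(B)}\lesssim{}&\|(F_1,F_2)\|_{H^1(B')}+\|F_3\|_{H^2(B')}\\
&+\|h\|_{H^{3/2}(B')}+\|(\mathsf d,\mathsf u,\mathsf p)\|_{L^2(B')} .
\end{aligned}
$$

*Each norm is taken over the part of the ball on which the function is defined.*

**Proof.** Flatten the interface and reflect the solid side. This turns (A.1) into a boundary value problem for a properly elliptic system in the sense of Douglis and Nirenberg, with six boundary conditions.

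By [ADN64, §10], the stated local estimate holds whenever the complementing condition is satisfied. Its constant depends only on bounds for the coefficients, the ellipticity constant, and a lower bound for the minors expressing that condition. These quantities depend continuously on the parameters. By compactness of $\Pi$, it suffices to verify the complementing condition at each point of $\Pi$.

Consider the homogeneous problem on two half-spaces. Take a solution that has a nonzero tangential Fourier frequency and decays exponentially in the normal direction. We must show that it vanishes. Integrating in the normal variable, put

$$
a_s=\int\mathbb C\nabla\mathsf d:\overline{\nabla\mathsf d},\qquad a_f=2\int|e(\mathsf u)|^2 .
$$

Let $t_s=(\mathbb C\nabla\mathsf d)\nu$ and $t_f=(2e(\mathsf u)-\mathsf pI)\nu$ be the tractions on the interface. Integration by parts gives

$$
a_s=t_s\cdot\overline{\mathsf d},\qquad a_f=-t_f\cdot\overline{\mathsf u},\qquad t_s=\gamma t_f .
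$$

If $a_s=0$, then $\mathsf d$ is a decaying rigid motion, hence zero. Likewise, $a_f=0$ implies $\mathsf u=0$ and then $\mathsf p=0$.

For parameters $(1,\kappa,\gamma)$ we obtain $\overline\kappa a_s+\gamma a_f=0$. If $\kappa\ne0$, then $\operatorname{Re}\kappa\ge0$ forces $a_s=0$. Then $\mathsf u$ vanishes on the interface, and $a_f=0$. If $\kappa=0$, then $\mathsf u$ vanishes on the interface, so $a_f=0$. This gives $t_s=0$ and $a_s=0$.

For parameters $(\kappa,1,1)$ we obtain $a_s+\overline\kappa a_f=0$. The same argument applies with the two phases exchanged. ∎
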